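\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\SL}{\mathbb S}
\newcommand{\eps}{\epsilon}
\newcommand{\sig}{\sigma_3}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rhp}{Riemann-Hilbert Problem}[section]
\numberwithin{equation}{section}

\begin{document}
\title{The semiclassical limit of focusing NLS for square barrier data at all times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jenkins and McLaughlin found the semiclassical asymptotics of the focusing nonlinear Schr\"odinger equation with data $q\chi_{[-L,L]}$ up to a second breaking time. We remove the restriction on time. At every point with $|x|<L$ and $t>0$, including points of breaking, the solution is asymptotic to a finite-gap wave, with a power-law error. The genus is $2qt/L+O(1)$, which confirms the linear growth predicted by El, Khamis and Tovbis. The $g$-function is obtained without an ansatz, by minimizing an energy over maps into a tree.
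\end{abstract}
\maketitle

\section{Introduction and background}

We consider the focusing nonlinear Schr\"odinger (NLS) equation with square barrier data,
\begin{equation}\label{nls}
i\eps\psi_t+\frac{\eps^2}{2}\psi_{xx}+|\psi|^2\psi=0,\qquad
\psi(x,0)=\begin{cases}q&|x|\le L\\0&|x|>L,\end{cases}
\end{equation}
where $q,L>0$. Our goal is to describe $\psi$ as $\eps\downarrow0$ at each fixed point over the barrier, however large $t$ may be.

The modulation equations of focusing NLS are elliptic, and the rigorous results on this limit come from the steepest descent analysis \cite{DZ93} of a Riemann-Hilbert problem (RHP). For special analytic data see \cite{KMM,TVZ}. The main step is to find a $g$-function. This is usually done by an ansatz of fixed genus, which has to be replaced at each breaking curve. More general constructions are studied in \cite{KR,B}. Lyng and Miller \cite{LM} found that at the second breaking curve of the $N$-soliton a single interpolant of the residues no longer suffices.

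For \eqref{nls}, Jenkins and McLaughlin \cite{JM} showed that $\psi=O(\eps^{1/2}\log\eps)$ for $|x|>L$. For $|x|<L$ they obtained genus zero and genus one asymptotics, with the same error, up to a second breaking time $T_2(x)$. They left open whether the higher harmonics of the reflection coefficient matter later. El, Khamis and Tovbis \cite{EKT} constructed the genus two modulation beyond $T_2$ and predicted from numerics that the genus grows linearly in $t$. A preprint of Kamvissis \cite{K} asserts that a finite genus ansatz is generically valid for all times. It restricts $\eps$ to a sequence, replaces the eigenvalues by their limiting density, and assumes that $iq$ is not a band endpoint, whereas in \cite{JM} and below $iq$ always is one. We do not use that preprint, and we know of no earlier error estimate beyond $T_2$.

We treat all the harmonics at once. Each gives an interpolant of the residues, and we arrange the interpolants as the ends of a tree. The $g$-function is read off from a harmonic map into this tree. The tools for such maps come from \cite{GS,W,CTV}. In our problem the edge lengths vary with the spectral parameter and the eigenvalues act as a source. In the error analysis we use $\bar\partial$-extensions as in \cite{MM} and, in the spirit of \cite{DZ03}, an a priori bound in place of local models on the real axis.

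\subsection{Statement of the main results}
Let $\alpha_0,\dots,\alpha_G\in\C^+$ be distinct and let $\theta\in\R^{G+1}$. Let $\mathcal C_k$ be disjoint arcs, symmetric about $\R$, running from $\bar\alpha_k$ to $\alpha_k$.

\begin{rhp}[finite-gap model]\label{rhp:Y}
Find $Y$, analytic off $\bigcup\mathcal C_k$, with at most quarter-root singularities at the endpoints, such that $Y=I+O(1/z)$ at infinity and
\[
Y_+=Y_-\mat{0}{-e^{-i\theta_k}}{e^{i\theta_k}}{0}\quad\text{on }\mathcal C_k .
\]
\end{rhp}

This problem is uniquely solvable for every real $\theta$ (see \cite{Z} and \cite[Section 2]{BT}). The solution is continuous and periodic in $\theta$, and lies in $SU(2)$ on $\R$. The function
\[
\psi_{\rm fg}(\alpha,\theta)=2i\lim_{z\to\infty}zY_{12}
\]
is the usual ratio of theta functions of the genus $G$ curve $\mathcal R^2=\prod(z-\alpha_k)(z-\bar\alpha_k)$. On this curve let $\mathsf p=z+O(1/z)$ and $\mathsf q=z^2+O(1/z)$ be the abelian integrals of the second kind with real periods. As in \cite{JM}, we omit the values $\eps=4qL/((2n+1)\pi)$, at which an eigenvalue is born at the origin.

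\begin{thm}\label{main}
Let $\mathcal S=(-L,L)\times(0,\infty)$. To every $(x,t)\in\mathcal S$ there correspond distinct points $\alpha_0=iq,\alpha_1,\dots,\alpha_G$ in $\C^+$, arcs $\mathcal C_k$, and vectors $\Omega,\Omega^0\in\R^{G+1}$, all independent of $\eps$, with the following properties.
\begin{enumerate}[i.]
\item At every point of $\mathcal S$ the solution of \eqref{nls} satisfies
\[
\psi(x,t)=\psi_{\rm fg}\bigl(\alpha,\ \eps^{-1}\Omega+\Omega^0\bigr)+O(\eps^{1/3}).
\]
\item $|G-2qt/L|\le C$, where $C$ is an absolute constant.
\item Let $\mathcal B$ be the set of transition points, defined after Proposition \ref{triple}. Then $\mathcal S\setminus\mathcal B$ is open, and on its compact subsets the error in (i) is uniformly $O(\eps^{1/2})$. On $\mathcal S\setminus\mathcal B$ the genus is locally constant, and the $\alpha_k$ are $C^1$ solutions of the Whitham equations
\[
\partial_t\alpha_k\,d\mathsf p(\alpha_k)=\partial_x\alpha_k\,d\mathsf q(\alpha_k).
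\]
Moreover $\partial_x\Omega_k=2\mathsf p(\alpha_k)$ and $\partial_t\Omega_k=2\mathsf q(\alpha_k)$.
\end{enumerate}
\end{thm}

Some comments are in order.
\begin{enumerate}[1.]
\item The $\alpha_k$ are determined by the unique solution of the variational problem in Section \ref{sec:var}, and the phases are given by \eqref{phases}. Together with the exterior result of \cite{JM}, the theorem covers all $t>0$ and all $x\ne\pm L$.
\item The higher harmonics do matter. The number of interpolants in use grows in proportion to $t$.
\item The two $g$-functions of \cite{JM} belong to the case $J=1$ of Proposition \ref{islands}. Their stationary points are simple, so part (iii) removes the logarithm from the error in those regions.
\item We expect $\mathcal B$ to be a union of curves, but we do not prove this. Parts (i) and (ii) hold on $\mathcal B$ regardless.
\end{enumerate}

\subsection{Outline of the rest of the paper}
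Section \ref{sec:scat} introduces the interpolants. Section \ref{sec:var} solves the variational problem, and Section \ref{sec:top} determines the structure of its solution. We build a parametrix in Section \ref{sec:par} and estimate the error in Section \ref{sec:err}. Section \ref{sec:dep} treats the dependence on $(x,t)$.

The identity $\psi(x,t;\eps,q,L)=q\,\psi(x/L,qt/L;\eps/(qL),1,1)$ lets us take $q=L=1$. Thus $|x|<1$ and $t>0$ from now on. The $\sigma_k$ are the Pauli matrices, and $\dagger$ is the Hermitian adjoint.

\section{Scattering data and a family of interpolants}\label{sec:scat}

Let $\nu=\sqrt{z^2+1}\sim z$ be cut along $[-i,i]$. Write $\nu=u+iy$, and put
\[
\vartheta=tz^2+xz,\qquad \rho=\frac{-i}{\nu+z},\qquad X=e^{4i\nu/\eps},\qquad c_{-\infty}=\rho\,\frac{1-X}{1-\rho^2X}.
\]
Note that $|\rho|<1$ off the cut.

We use the following facts from \cite[Section 2]{JM}. The reflection coefficient is $r=c_{-\infty}e^{-2iz/\eps}$, and $\psi=2i\lim zm_{12}$. Here $m$ is meromorphic off $\R$, $m=I+O(1/z)$, $\det m=1$, and $m(z)=\sigma_2\overline{m(\bar z)}\sigma_2$. With $R=\left(\begin{smallmatrix}1&0\\re^{2i\vartheta/\eps}&1\end{smallmatrix}\right)$, we have $m_+=m_-R^\dagger R$ on $\R$, and $mR^{-1}$ has no poles in $\C^+$. It follows that
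\begin{equation}\label{Phi}
\Phi=m\,e^{-i(\vartheta-z)\sig/\eps}\mat{1}{0}{-c_{-\infty}}{1}
\end{equation}
is analytic in $\C^+$ and belongs to $SU(2)$ on $\R$.

For odd $j$ define
\begin{equation}\label{cj}
c_j=c_{-\infty}+2i\nu\,\frac{(\rho^2X)^{(1-j)/2}}{1-\rho^2X},\qquad
\gamma_j=c_{j-2}-c_j=-2i\nu\,(\rho^2X)^{(1-j)/2}.
\end{equation}
Since $c_{-1}=\rho$, each $c_j$ is a Laurent polynomial in $X$. In particular it has no poles at the eigenvalues. Changing the sign of $\nu$ at fixed $z$ inverts $\rho$ and $X$, and so sends $c_j$ to $c_{-j}$ and $\gamma_j$ to $-\gamma_{2-j}$. Also
\begin{equation}\label{size}
|\gamma_j|=|2\nu\rho^{1-j}|\,e^{2(j-1)y/\eps}.
\end{equation}

\section{Constructing the $g$-function: a variational problem}\label{sec:var}

We work in the $\nu$-plane. Let $\SL$ be $\C$ minus the \emph{slits} $(-\infty,-1]$ and $[1,\infty)$. The map $z=i\sqrt{1-\nu^2}$ makes $\SL$ a double cover of $\C^+$. The half-plane $\HH=\{y>0\}$ is the physical sheet, and $(-1,1)$ covers the segment $(0,i]$ where the eigenvalues lie. We write $f^\sharp(\nu)=f(\bar\nu)$.

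\subsection{Harmonic sections of a comb}
The \emph{comb} over $\nu$ is a metric tree. It consists of a line, the \emph{spine}, with coordinate $s$, and for each odd $j$ a half-line, the \emph{tooth} $j$, attached at the vertex $v_j=\{s=j|y|\}$. The open intervals between consecutive vertices are \emph{edges}. The \emph{star} of $v_j$ is the tooth $j$ together with the two adjacent edges.

A section $p$ is given by $s$ and by heights $d_j\ge0$, at most one of them positive, with $(s-j|y|)d_j=0$. We put
\[
d=\sum d_j,\qquad \dist(p,p')=|s-s'|+\sum|d_j-d_j'|.
\]
The ends of the comb are labelled by the odd integers and $\pm\infty$, and $[e,e']$ is the geodesic between two ends. The Busemann functions are
\[
\beta_j=\bigl|s-j|y|\bigr|+d-2d_j,\qquad \beta_{\pm\infty}=\mp s+d ,
\]
and we set $b_j=\beta_j-|y|$. For two ends, $\beta_e+\beta_{e'}\ge l_{ee'}|y|$ with a constant $l_{ee'}$, and equality holds exactly on $[e,e']$. In particular $b_{j-2}+b_j=0$ on $[j-2,j]$.

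Consider a continuous section that has $s=0$ on $\R$ and uses locally finitely many teeth. We call it \emph{harmonic} if every $b_j$ is subharmonic and $\beta_{\pm\infty}$ are subharmonic off $\R$. This property is preserved by real translations and by $p\mapsto p^\sharp$. We record two consequences.

First, if an open set is mapped into $[j-2,j]$, then $b_j$ is harmonic on it, because $b_j$ and $-b_j=b_{j-2}$ are both subharmonic. The same holds, off $\R$, for the Busemann functions of any geodesic. Thus $P_j=d_j+|y|$ is harmonic where $d_j>0$, and so it is subharmonic everywhere.

Second, let
\[
f^\pm_\mu=\bigl(\pm(s-\mu|y|)\bigr)^++\sum_{\pm(j-\mu)>0}d_j .
\]
Where it is positive, $f_\mu^\pm$ equals $\beta_{\mp\infty}\mp\mu|y|$, so it is subharmonic off $\R$. If $\mu$ is an integer it is also subharmonic across $\R$. Indeed, near a real point where it is positive, it equals $P_j+(|j-\mu|-1)|y|$ for some $j\ne\mu$.

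\begin{lem}\label{distlem}
The distance between two harmonic sections is subharmonic.
\end{lem}
\begin{proof}
It suffices to work near a point where the distance is positive. If $d_j>d_j'$ there for some $j$, the distance equals $b_j'-b_j$ nearby, and $b_j$ is harmonic. The case $d_j<d'_j$ is the same. Otherwise $y\neq0$, both points lie on the spine, and, say, $s'<\mu|y|<s$ with $\mu$ not an integer. Then the distance equals $f_\mu^+(p)+f_\mu^-(p')$.
\end{proof}

\subsection{Existence and a priori bounds}
Let $p_0$ be the section on the spine with $s_0=2tu|y|+xy$. It is harmonic off $\R$.

\begin{prop}\label{exist}
There is a unique harmonic section $p$ on $\SL$ such that $s,d\to0$ on the slits and $\dist(p,p_0)\to0$ at infinity. With an absolute constant $C$, it has the following properties.
\begin{enumerate}[(a)]
\item $\dist(p,p_0)$ is at most the Poisson integral of $d|_{[-1,1]}$, and $d\le C/t$. In particular $\dist(p,p_0)=O(|y|/|\nu|^2)$ at infinity.
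\item $d_j\equiv0$ for $|j|>2t+C$.
\item $s(-\nu)=-s(\nu)$ and $d_j(-\nu)=d_{-j}(\nu)$.
\item $\dist(p,p^\sharp)\le2|x||y|$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Minimization.} At first keep only the teeth $|j|\le n$, with $n$ odd. Among sections with $s-s_0\in\dot H^1_0(\C\setminus\R)$ and $d_j\in\dot H_0^1(\SL)$, minimize
\[
\mathcal E=\frac12\iint\bigl(|\nabla(s-s_0)|^2+|\nabla d|^2\bigr)-2\int_{-1}^1d\,du .
\]
The functional is coercive by the Poincar\'e inequality, and the constraints survive convergence almost everywhere. So a minimizer $p$ exists.

\emph{Subharmonicity.} Compare sections that agree outside a compact subset of $\SL$. Expand $|\nabla b_j|^2$ and use three facts:
\begin{itemize}
\item $\iint\nabla|y|\cdot\nabla f=-2\int_\R f\,du$ for compactly supported $f$;
\item $s=0$ on $\R$;
\item $|s-j|y||=|k-j||y|$ on the tooth $k$.
\end{itemize}
This gives
\[
\mathcal E=\frac12\iint|\nabla b_j|^2+2\sum_{k\ne j}(|k-j|-2)\int d_k\,du+\text{const}.
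\]
Let $\varphi\ge0$ be a test function, and move $p$ a distance $\delta\varphi$ toward the end $j$. The new section is admissible, $b_j$ becomes $b_j-\delta\varphi$, and no $d_k$ with $k\neq j$ increases. Since $|k-j|\ge2$, minimality gives $\iint\nabla b_j\cdot\nabla\varphi\le0$. So $b_j$ is subharmonic. For variations supported off $\R$ we have $\mathcal E=\frac12\iint|\nabla\beta_{\pm\infty}|^2+\text{const}$, and the same argument applies to $\beta_{\pm\infty}$.

\emph{Continuity.} Every point of the comb lies on a geodesic issuing from a given end $e$. Hence, almost everywhere,
\begin{equation}\label{maxid}
\beta_e=\max_{e'\ne e}\bigl(l_{ee'}|y|-\beta_{e'}\bigr).
\end{equation}
In particular these subharmonic functions are locally bounded off $\R$. They are therefore approximately continuous at every point, and \eqref{maxid} holds everywhere off $\R$. Its left side is upper semicontinuous and its right side is lower semicontinuous. So $p$ is continuous off $\R$.

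Next, $(|s|-n|y|)^+$ is subharmonic off $\R$ with zero trace, so $s=O(|y|)$ locally. Hence $b_j=\max_{k\ne j}(-b_k)+O(|y|)$, and the same argument gives continuity on $(-1,1)$. Finally, $P_j\ge0$ is subharmonic with zero trace on the slits, so it tends to zero there. Extended by zero, it is subharmonic in $\C$.

\emph{Bounds.} By Lemma \ref{distlem}, $\dist(p,p_0)$ is subharmonic off $\R$. It has finite Dirichlet integral and boundary values $d$, so it lies below the Poisson integral of $d$.

Let $d_{\max}=d_j(u_0)$ be the maximum of $d$ on $[-1,1]$. Wherever $d_j>0$ we have $|y|\,|2tu\pm x-j|\le d_{\max}$. If $C_0$ is a large absolute constant, this inequality fails on at least half of the circle of radius $R_0=C_0\sqrt{d_{\max}/t}$ about $u_0$. The mean value inequality for $P_j$ gives $d_{\max}\le d_{\max}/2+R_0$. So $d_{\max}\le C/t$, which proves (a).

On the boundary of the rectangle $|u|<1+1/t$, $|y|<1/t$, the Poisson integral is at most $C|y|$. Hence $|s|\le\mu|y|$ there, for an integer $\mu\le2t+C$. By the maximum principle, $f_\mu^+=f_{-\mu}^-=0$ in the rectangle. Teeth with $|j|>\mu$ are then absent over $[-1,1]$, and by the maximum principle they are absent everywhere.

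Now take $n>\mu$. For $j>n$ we have $b_j=b_n+(j-n)|y|$ in the rectangle, and $\beta_j=\max(\beta_{-\infty}-j|y|,\,\beta_{+\infty}+j|y|)$ off $\R$. The case $j<-n$ is symmetric. So $p$ is harmonic for the full comb, and (b) holds.

Uniqueness follows from Lemma \ref{distlem}, and (c) follows from uniqueness. Finally, $\dist(p,p^\sharp)-2|x|y$ is subharmonic in $\HH$, vanishes on $\R$, and tends to zero at infinity. This proves (d).
\end{proof}

Inequality (d) is where the hypothesis $|x|<1$ enters. It says that $p$ and $p^\sharp$ are closer than the length of an edge.

\subsection{Local regularity}
Put $\kappa_j=2i\partial_\nu\beta_j$, $\Pi_j=2i\partial_\nu P_j$ and $\varsigma_j=(-1)^{(j-1)/2}$.

\begin{lem}\label{local}
\begin{enumerate}[(a)]
\item On an open set off $\R$ that is mapped into the star of $v_j$, the function $Q=\kappa_j^2$ is analytic. Suppose $p=v_j$ at a point where $Q$ vanishes to order $k\ge0$. Then nearby $\dist(p,v_j)=|\im\int\sqrt Q\,d\nu|$. Each of the $k+2$ sectors so defined is mapped into one branch at $v_j$, and adjacent sectors go to different branches.
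\item On such sets $\mathcal D=\varsigma_j\sgn(y)\cos(\frac\pi2\kappa_j)$ does not depend on $j$. It is analytic off $\R$ and on $\{d>0\}$. Where $d_j>0$ we have $\mathcal D=\varsigma_j\sin(\frac\pi2\Pi_j)$, and $|\re\Pi_j|\le|x|$ at the real points of this set.
\item $|\im\kappa_j|=|\partial_up|$ is locally bounded in $\SL$. Near an open real interval on which $d=0$, it is $O(|y|)$.
\item To such an interval, $p/|y|$ extends continuously from each side, as a map into the comb with $|y|=1$. At a point where the limit is $v_j$, $Q$ extends analytically and (a) holds, with at least two sectors on that side.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The pair $(s-j|y|,d_j)$ is a map into a fixed tripod, and $\mathcal E$ differs locally from its Dirichlet energy by a constant. Inner variations show that its Hopf differential $Q$ is analytic (compare \cite{W}). In the coordinate $\int\sqrt Q\,d\nu$ the map depends only on the imaginary part and has unit speed. The Busemann functions are convex along this path, so it is a geodesic. This gives the description, provided $Q\not\equiv0$. If $Q$ vanished on an open set, then $\mathcal D$ would be constant and $\partial_up$ would vanish in a half-plane. That is impossible for $t>0$.

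(b) On an edge $\kappa_j+\kappa_{j+2}=2\sgn y$, and on a tooth $\kappa_j=\sgn y-\Pi_j$. The last claim is Proposition \ref{exist}(d), because $\dist(p,p^\sharp)=|P_j-P_j^\sharp|$ near a real point with $d_j>0$.

(c) The functions $|h|^{-1}\dist(p(\cdot+h),p)$, $h\in\R$, are subharmonic and bounded in $L^2_{\rm loc}$. For small $h$ they vanish on any compact part of the interval.

(d) Here $p=O(|y|)$. If $f$ is subharmonic for $y>0$, then $f(u,|\mathbf y|)/|\mathbf y|$ is subharmonic in $(u,\mathbf y)\in\R\times\R^3$ for $\mathbf y\ne0$. If it is bounded, the line $\mathbf y=0$ is removable. Apply this to the Busemann functions, and use \eqref{maxid} as before to get continuity.

If the limit is $v_j$, then $Q$ is bounded by Caccioppoli's inequality. By (c) it is real and nonnegative on the interval, so it extends by reflection. A single sector would mean $Q\neq0$, and then the limit would not be $v_j$.
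\end{proof}

\section{Topological structure of the solution}\label{sec:top}

For odd $j$ let
\[
\Sigma_j^\pm=\{\pm(s-jy)>0\}\cap\HH,\qquad \Sigma_j^0=\{d_j>0\}\cap\HH .
\]
These are the positivity sets of $f_j^\pm$ and $d_j$, which are subharmonic in $\HH$. Let $I_j=\{d_j>0\}\cap\R$.

\subsection{The locus of the eigenvalues}

\begin{prop}\label{islands}
There is an odd $J\ge1$, with $|J-2t|\le C$, such that the nonempty sets $I_j$ are intervals $I_{-J}<I_{2-J}<\dots<I_J$. They fill $(-1,1)$ except for their endpoints. A neighborhood of the common endpoint of $I_{j-2}$ and $I_j$ is mapped into $[j-2,j]$, and $|\partial_yb_j|<1$ there. All the sets $\Sigma_j^\pm$ and $\Sigma_j^0$ are connected.
\end{prop}

\begin{proof}
\emph{Step 1: connectedness.} For even $k$ let
\[
H_k=(f_k^+-f_k^-)+(f_k^+-f_k^-)^\sharp .
\]
Suppose $H_k\ge0$ at a point off $\R$. If one of $p,p^\sharp$ has $f_k^-=a>0$, then the other has $f_k^+\ge a$, and Proposition \ref{exist}(d) gives $a<|y|$. So each of the two either has $f_k^+>0$ or lies in the edge between $v_{k-1}$ and $v_{k+1}$. In that edge $f_k^+-f_k^-$ is harmonic. At a real point with $H_k>0$, the function $f_k^-$ vanishes nearby.

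These remarks, and the same ones with the signs reversed, show three things:
\begin{itemize}
\item $H_k^+$ and $H_k^-$ are subharmonic in $\SL$;
\item $H_k$ is harmonic near each of its zeros in $\HH$;
\item $\{\pm H_k>0\}\cap\HH\subset\Sigma_{k\mp1}^\pm$.
\end{itemize}

At infinity, $H_k=2|y|\bigl(2tu-k+O(|\nu|^{-2})\bigr)$. By the maximum principle, each component of $\{H_k>0\}$ meets the far region where $2tu-k\gg|\nu|^{-2}$. Since $H_k=H_k^\sharp$, we can fold paths into $\HH$. So $\{H_k>0\}\cap\HH$ is connected and contains the far region next to the positive axis. Likewise $\{H_k<0\}\cap\HH$ is connected and contains the far region next to the negative axis.

By the maximum principle, a component of $\Sigma_j^+$ either meets the far region or borders some $I_l$ with $l>j$. In the second case it meets $\{H_{j+1}>0\}$. Hence $\Sigma_j^+$ is connected, and so is $\Sigma_j^-$.

\emph{Step 2: the $I_j$ are ordered intervals.} We have $H_k>0$ on $I_j$ for $j>k$, and $H_k<0$ on $I_j$ for $j<k$. The two connected sets of Step 1 are disjoint, so planarity gives $I_j<I_l$ for $j<l$.

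The function $S_j=b_j+b_j^\sharp$ is subharmonic. If the segment from $p$ to $p^\sharp$ meets the closed tooth $j$, then
\begin{equation}\label{Sj}
S_j\le\dist(p,p^\sharp)-2|y|\le-2(1-|x|)|y| .
\end{equation}
Otherwise $p$ and $p^\sharp$ lie on the same side of $v_j$, and $S_j$ equals $H_{j+1}$ or $-H_{j-1}$. So $S_j\le0$ wherever $H_{j+1}\le0\le H_{j-1}$.

Take $u_1<u_2$ in $I_j$. Join them by an arc in $\{H_{j+1}<0\}\cap\HH$, and reflect the arc. Inside the resulting curve $H_{j+1}\le0$, by the maximum principle. In the same way $H_{j-1}\ge0$ near $(u_1,u_2)$. So $S_j\le0$ near $[u_1,u_2]$, and $S_j<0$ there by the strong maximum principle. Thus $[u_1,u_2]\subset I_j$.

Each component of $\Sigma_j^0$ borders $I_j$, again by the maximum principle. So $\Sigma_j^0$ is connected.

\emph{Step 3: the zeros of $d$ are isolated.} By Step 2 and Proposition \ref{exist}(b), it suffices to rule out an interval in $(-1,1)$ on which $d=0$. At a point $u_0$ of such an interval, consider the two limits of $p/|y|$ from Lemma \ref{local}(d). The segment joining them meets no closed tooth. If it did, the estimate \eqref{Sj} would make some $S_j$ negative off $\R$ near $u_0$, although $S_j(u_0)=0$.

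So near $u_0$ the section lies in one edge, say between $v_{j-2}$ and $v_j$. Then $b_j$ is harmonic and vanishes on $\R$, so $H_{j-1}=-S_j$ vanishes on an open set. Since $H_{j-1}$ is harmonic near each of its zeros, it vanishes throughout $\HH$. This contradicts its behavior at infinity.

\emph{Step 4: the junctions.} Let $u_0$ separate $I_l$ on the left from $I_j$ on the right, so that $l<j$. By Lemma \ref{local}(b) and (c), $\mathcal D$ has a removable singularity at $u_0$. At real points nearby it takes values in $\sin(\frac\pi2\{|\re\zeta|\le|x|\})$. So $\frac2\pi\arcsin\mathcal D$ is analytic at $u_0$. It equals $2i\partial_\nu h$ for a harmonic function $h$ with $h(u_0)=0$. We have $|h_y|<1$ near $u_0$, $h=\varsigma_jP_j$ along $I_j$, and $h=\varsigma_lP_l$ along $I_l$.

In a small box above $u_0$, the set $\{|h|>y\}$ consists of two regions under graphs, one over $I_l$ and one over $I_j$. By continuation, $p$ lies there in the teeth $l$ and $j$, at height $|h|-y$. By Lemma \ref{local}(a), on crossing the right graph $p$ enters an edge at $v_j$, with $\beta_j=y-\varsigma_jh$. On the connected set $\{|h|<y\}$ this lies strictly between $0$ and $2y$, so $p$ stays in that edge. On the left graph $p$ reaches $v_l$. Hence $l=j-2$, and the box is mapped into $[j-2,j]$. The same argument applies below $\R$.

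By Proposition \ref{exist}(c), the labels run from $-J$ to $J$ for some $J$.

\emph{Step 5: the size of $J$.} Proposition \ref{exist}(b) gives $J\le2t+C$. For the lower bound we may assume $t\ge2$ and $\mu:=\lfloor2t\rfloor-5>J+1$. Consider the disc of radius $1/t$ about $1-1/t$. There $f_\mu^-(p_0)=0$, so $f_\mu^-\le C/t$.

The function $f_\mu^--(\mu-J-1)|y|$ equals $P_j+(J-j)|y|$ near $I_j$, so it is subharmonic in the disc. It is nonnegative at the center. The mean value inequality gives $\mu-J-1\le C$.
\end{proof}

\subsection{Triple points and the real axis}
A \emph{triple point} is a point of $\HH$, or of the upper side of an open slit, that has three sectors in the sense of Lemma \ref{local}.

\begin{prop}\label{triple}
\begin{enumerate}[(a)]
\item There are never more than three sectors at a point, and they belong to different sets among $\Sigma_j^\pm,\Sigma_j^0$. For each $j$ there is at most one triple point in $\HH$. There is exactly one if $|j|<J$.
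\item For $|j|\le J$ the set $\Sigma_j^0$ is bounded by a real interval and one arc in $\HH$. The interval is $\overline{I_j}$, extended along the adjacent slit if $j=\pm J$. At points of the open slits where $d_j/y>0$, we have $\partial_u(d_j/y)\ne0$.
\item Near $z=0$, that is $\nu=1$, the function $P_J$ continues harmonically from $I_J$ to a function
\[
P=a_0\im z+O(|z|\im z),\qquad a_0\ge0 .
\]
If $a_0>0$, a half-disc about $z=0$ is mapped into the tooth $J$. If $a_0=0$, it is mapped into a single geodesic $[J,J\pm2]$, and along the slits $p/|y|$ tends to interior points of its edge.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By the maximum principle, none of the three sets can enter a Jordan domain in $\HH$ whose boundary avoids that set. Suppose two sectors at one point belonged to the same connected set. A loop through them would enclose a sector of another set, which is impossible. Two triple points would be joined by three disjoint arcs, one in each set. Two of these arcs would enclose the third, which is also impossible. Existence is shown along with (b).

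(b) There are points arbitrarily far from $\R$ where $\Sigma_j^+$ and $\Sigma_j^-$ share a boundary arc. Otherwise $\beta_j$ would be harmonic on far discs of radius $1/(4t)$ centered on the line $2tu+x=j$. This contradicts $\beta_j=|s_0-jy|+o(1)$.

Through such a point runs a curve that lies in $\Sigma_j^-$ before the point and in $\Sigma_j^+$ after it. We can end this curve on the far real axis, or on $I_{j\pm2}$ when these exist. It follows that $\Sigma_j^0$ is bounded, and that its closure can meet the right slit only if $j=J$, and the left slit only if $j=-J$.

Let $h\ge0$, and let $\xi>1$ lie in the closure of $\{d_J>hy\}\cap\HH$. Each component of this set borders $I_J$, so a path in it joins $\xi$ to $I_J$. The path and a real segment bound a domain. On its boundary, and hence inside, $\beta_J+hy\le0$.

For $h=0$ this shows that $\overline{\Sigma_J^0}$ meets the slit in an interval starting at $1$. For $h>0$ it shows that no sector at $\xi$ with $d_J<hy$ lies to the left of a sector with $d_J>hy$. So the harmonic function $d_J-hy$ has at most two sectors at $\xi$. This gives $\partial_u(d_J/y)\ne0$. The left slit is treated in the same way.

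The set $\Sigma_j^0$ has no holes, by the maximum principle, so its boundary in $\HH$ is one arc. If $|j|<J$, this arc borders $\Sigma_j^-$ at its left end and $\Sigma_j^+$ at its right end. So it contains a triple point.

(c) The only zeros of $\mathcal D^2-1$ of odd order are at triple points, and there are finitely many of these. So $\Pi_J$ continues from $I_J$ to an analytic function $\Pi$ on a half-disc about $z=0$, with $|\im\Pi|=|\partial_up|$. By Lemma \ref{local}(c) and reflection, $\Pi$ is analytic in the punctured disc and real on $\R$.

Finite energy means that $z\im\Pi\in L^2$, so $\Pi$ has at most a simple pole. Since $d\nu=z\,dz/\nu$, the function $P=\im\int\Pi\,d\nu$ has the stated form. We have $a_0\ge0$ because $P>0$ on $I_J$. If $a_0>0$, then $P>|y|$ in a half-disc, and $p$ lies in the tooth.

If $a_0=0$, then $\Pi(0)\in[-|x|,|x|]$, so $|P_y|<1$ nearby. As in Step 4 above, on each side of $\R$ the section lies in the tooth where $P>|y|$, and in one adjacent edge where $|P|<|y|$. If the two edges were different, we would have
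\[
\dist(p,p^\sharp)=2y-P-P^\sharp=(2+o(1))y
\]
just above the slit. This contradicts Proposition \ref{exist}(d).
\end{proof}

We define $\mathcal B$ as the set of $(x,t)$ for which there is a triple point on a slit or $a_0=0$. Let $\alpha_1,\dots,\alpha_G$ be the triple points in $\HH$, viewed in the $z$-plane, and let $\alpha_0=i$. Then $|G-J|\le1$, so part (ii) of Theorem \ref{main} follows from Proposition \ref{islands}.

\section{Constructing a global parametrix}\label{sec:par}

\subsection{Bands and pole removing factorizations}
We return to the $z$-plane. The function
\[
B=y-s+d\qquad(\nu\in\overline\HH)
\]
is continuous on $\overline{\C^+}$, by Proposition \ref{exist}(c). It plays the role of the $g$-function, and $B=-\im(\vartheta-z)+O(1/z)$ at infinity.

By Section \ref{sec:top}, every point of $\overline{\C^+}$ that is not a triple point has a neighborhood, which we call a \emph{chart}, of one of two kinds.
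\begin{enumerate}[1.]
\item The chart is mapped into $[j,+\infty]$, with $j$ odd or $j=-\infty$. If it meets $[0,i]$, it is mapped into the tooth $j$. Then $B$ is harmonic. We put $(c,a)=(c_j,0)$.
\item The chart is mapped into $[j-2,j]$. Then $b_j+y$ is harmonic, and $B+(j-1)y=|b_j+y|$. We put
\[
(c,a)=\begin{cases}(c_j,\ 1/\gamma_j)&\text{where }b_j+y<0\\ (c_{j-2},\ -1/\gamma_j)&\text{where }b_j+y>0.\end{cases}
\]
\end{enumerate}
On charts that meet $[0,i]$ we continue $\nu$ analytically. The symmetries of $p$, $c_j$ and $\gamma_j$ show that the choice of sheet does not matter. A neighborhood of infinity is a chart with $j=-\infty$.

The \emph{bands} are the curves $b_j+y=0$ in charts of the second kind. Equivalently, they are the common boundaries of $\Sigma_j^0$ and $\Sigma_j^-$. The arc with label $j\ge3$ continues across $(0,i)$ into the arc with label $2-j$, which ends at a triple point. The arc with label $1$ starts at $i$. The arc with label $-J$, if present, has a triple point as an end.

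So the union $\Gamma$ of the bands consists of disjoint arcs, each with at least one end in $\C^+$. These ends are exactly $\alpha_0,\dots,\alpha_G$. In particular $\C^+\setminus\Gamma$ is connected.

In each chart define
\begin{equation}\label{F}
F=\mat10c1\mat1a01 .
\end{equation}
Let the subscripts $\pm$ denote the sides $\pm(b_j+y)>0$ of a band. By \eqref{cj},
\begin{equation}\label{Fjump}
F_+=F_-\mat{0}{-1/\gamma_j}{\gamma_j}{0}.
\end{equation}

On a compact subset of the overlap of two charts, we claim that
\begin{equation}\label{overlap}
|c-c'|\,e^{2B/\eps}+|a-a'|\,e^{-2B/\eps}=O(e^{-\delta\im z/\eps})\quad\text{for some }\delta>0 .
\end{equation}
Indeed, suppose $c=c_j$ and $c'=c_k$ with $k<j$. Then the overlap is mapped into the part of the spine where $s>jy$, and by \eqref{size} the first term is $O(e^{-2(s-jy)/\eps})$. If $a\ne a'$, the overlap misses the band, and $|\gamma_j|^{-1}e^{-2B/\eps}=O(e^{-2|b_j+y|/\eps})$. At a real point, $p/y$ cannot be the vertex in question. By Lemma \ref{local}(d) two of its branches would be visited, and this is excluded in the overlap. The claim follows.

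We now average $c$ and $a$ by a partition of unity, and use \eqref{F} to define $F$ globally. It is smooth off $\Gamma$ and the triple points, and it satisfies \eqref{Fjump}.

Call $z=0$, and the real ends of the arcs bounding $\Sigma^0_{\pm J}$, the \emph{special points}. Near $i$, near infinity, and near each special point that is not a triple point, we use a single chart. Near a real triple point we use two sector-shaped charts that overlap in the middle sector, with a cutoff $\chi_0$ depending on the angle. The middle sector lies on the spine, so these two charts can be chosen to differ only in $a$, or only in $c$ by $\gamma_j$.

\subsection{Factorization on the real axis}
For real $z$, treat $X$ as an independent variable on the unit circle, and let
\[
V(z,X)=F^\dagger F .
\]
This matrix is positive definite, has determinant one, and is analytic in a fixed annulus around $|X|=1$. It is smooth in $z$ up to each side of the special points, and smooth in $1/z$ at infinity.

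Given $\lambda\in\R$, give the monomial $X^k$ the \emph{order} $k$ on the diagonal, $k-\lambda$ in the $(1,2)$ entry, and $k+\lambda$ in the $(2,1)$ entry. We say that $K$ has \emph{type} $\lambda$ if $K^{\pm1}-I$ contain only monomials of positive order. The relevant value is
\[
\lambda(z)=-B/(2y).
\]
For this value, a monomial of order $o$, conjugated by $e^{-B\sig/\eps}$, has modulus $e^{-4oy/\eps}$. Norms in the next lemma are those of the Wiener algebra.

\begin{lem}\label{WH}
Let $V$ range over a compact smooth family of positive definite matrices, analytic in a fixed annulus. For each integer $n$ there is a unique factorization
\[
V=K_n^\dagger C_nK_n,\qquad C_n=\mat{C_{11}}{\bar\varrho_nX^n}{\varrho_nX^{-n}}{C_{22}},
\]
with $K_n$ of type $n$ and with $C_{11},C_{22},\varrho_n$ independent of $X$. The matrices $K_n^{\pm1}$ and $C_n^{\pm1}$, and their first derivatives in the parameters, are bounded uniformly in $n$. The number $\varrho_n$ and its first derivatives are $O(e^{-\delta|n|})$.
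\end{lem}

\begin{proof}
Conjugation by $\operatorname{diag}(X^n,1)$ reduces the problem to $n=0$. That case is the classical spectral factorization of a positive matrix function \cite{WM}. It is smooth in the parameters by the implicit function theorem. It remains to treat large $|n|$.

For $n\to-\infty$, write $V=U^\dagger DU$ with $U$ upper unipotent and $D$ diagonal. Factor the two scalar entries of $D$, and discard from $U_{12}$ the powers $X^k$ with $k\le n$. This gives a bounded $K'$ of type $n$ such that $(K')^{-\dagger}V(K')^{-1}$ is within $O(e^{-\delta|n|})$ of a constant positive diagonal matrix. The same bound holds for the derivatives.

The projections onto monomials of positive, zero and negative order have norm one for every $n$. So the implicit function theorem completes the factorization, with corrections $O(e^{-\delta|n|})$. For $n\to+\infty$ use lower triangular factors.
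\end{proof}

For $0<|\lambda-n|<1$ put
\begin{equation}\label{Klam}
K^\lambda=\mat10{\varrho_nX^{-n}/C_{22}}1K_n\quad(\lambda>n),\qquad
K^\lambda=\mat1{\bar\varrho_nX^n/C_{11}}01K_n\quad(\lambda<n).
\end{equation}
Then $K^\lambda$ has type $\lambda$, and $V=(K^\lambda)^\dagger CK^\lambda$ with $C$ constant and diagonal. Such a factorization is unique, as one sees by comparing orders. So the two choices of $n$ give the same $K^\lambda$.

For $V=V(z,\cdot)$ and $\lambda=\lambda(z)$ we have $\det K^\lambda=1$ and $C=\ell(z)^{\sig}$. This defines a function $\ell$ almost everywhere on $\R$. It does not depend on $\eps$, and $\log\ell$ is bounded. For large positive $z$ we have $K^\lambda=F$ and $\ell=1$. For large negative $z$, the identity
\[
V_{11}=\frac{(1+|\rho|^2)^2}{|1-\rho^2X|^2}
\]
and the upper triangular factorization give $\ell=(1+|\rho|^2)^2$, as in \cite{JM}. Thus $\log\ell=O(z^{-2})$.

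\subsection{The outer model}

\begin{rhp}[for $N$]\label{rhp:N}
Find $N$, analytic in $\C^+\setminus\Gamma$ with $\det N=1$, such that:
\begin{enumerate}[1.]
\item $Ne^{i(\vartheta-z)\sig/\eps}\to I$ as $z\to i\infty$.
\item $N$ has the jump \eqref{Fjump} on $\Gamma$, and $N^\dagger N=\ell^{\sig}$ almost everywhere on $\R$.
\item Away from the $\alpha_k$, $Ne^{B\sig/\eps}$ is bounded uniformly in $\eps$.
\item At $\alpha_1,\dots,\alpha_G$, $N$ has at most quarter-root singularities. At $i$, its first column is bounded and its second is $O(|z-i|^{-1/2})$.
\end{enumerate}
\end{rhp}

We first construct a harmonic function $\eta$ on $\C^+\setminus\Gamma$ with two properties. Its boundary values on $\R$ are $-\frac12\log\ell$. Near each band, $\eta+\frac12\log|2\nu\rho^{1-j}|$ is bounded and changes sign under continuation across the band.

To find it, subtract from $\eta$ a cutoff of $-\frac12\log|2\nu\rho^{1-j}|$ near each band. The remainder must be an odd function on the surface made of two copies of $\C^+$ glued along $\Gamma$. It must solve a Poisson equation with a bounded, compactly supported source and bounded boundary values. This problem has a unique bounded solution.

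Let $\phi$ and $W_0$ be the multivalued analytic functions on $\C^+\setminus\Gamma$ with
\[
\im\phi=-B,\qquad\re W_0=\eta,\qquad \phi-\vartheta+z\to0,\quad W_0\to0\quad(z\to i\infty).
\]
Put $W=i\phi/\eps+W_0$. Its periods are imaginary. By \eqref{size} and the identity $B+(j-1)y=|b_j+y|$, the function $\re W+\frac12\log|\gamma_j|$ changes sign under continuation across a band. So $\gamma_je^{W_++W_-}$ is a constant of modulus one along each band.

We seek $N=Ye^{-W\sig}$. Then $Y$ must have constant jumps in $SU(2)$, boundary values in $SU(2)$ on $\R$, and at most quarter-root singularities. A problem with constant jumps depends only on its monodromy.

Fix disjoint paths in $\C^+\setminus\Gamma$ from $i\infty$ to the points $\alpha_k$. Choose disjoint arcs from the $\alpha_k$ to $\R$ that do not cross these paths, and complete them by reflection to arcs $\mathcal C_k$. The loops along the paths generate the fundamental group of $\C^+\setminus\{\alpha_k\}$, and each crosses $\Gamma$ once. So, after moving the cuts, $Y$ is the solution of RHP \ref{rhp:Y} with $\theta=\eps^{-1}\Omega+\Omega^0$, where
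\begin{equation}\label{phases}
\Omega_k=2\bigl(\phi+(1-j)\nu\bigr)(\alpha_k),\qquad
e^{i\Omega_k^0}=\pm2i\nu\rho^{1-j}e^{W_{0+}+W_{0-}} .
\end{equation}
Here $j$ is the label of the band at $\alpha_k$, and $\phi$ and $W_0$ are continued along the $k$th path. The second expression is evaluated on that band, and its sign is fixed by the orientation.

This solves RHP \ref{rhp:N}. Condition 3 holds because $\theta$ ranges over a torus. Condition 4 holds at $i$ because $|e^{-W_0}|\asymp|z-i|^{1/4}$ there.

The matrix $\Psi_0=NF^{-1}$ has no jump on $\Gamma$. Near $i$ it is single valued and $O(|z-i|^{-1/2})$, so it is analytic there.

\subsection{Local corrections}
We modify $\Psi_0$ in three places.

\emph{Near $\alpha_1,\dots,\alpha_G$.} Here $\phi+(1-j)\nu-\Omega_k/2$ vanishes exactly like $(z-\alpha_k)^{3/2}$. After scaling by $\gamma_j^{\sig/2}$, the charts around $\alpha_k$ differ by the Stokes matrices of the Airy equation. The standard construction (\cite{DKMVZ}, and \cite[Section 5]{JM}) gives an analytic matrix $A_k$ of determinant one on a disc about $\alpha_k$, with $A_k\Psi_0^{-1}=I+O(\eps)$ on an annulus. We replace $\Psi_0$ by $A_k$ inside, and join the two by a cutoff on the annulus.

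\emph{Near the real axis.} Let $\mathsf d(z)$ be the distance from $\re z$ to the special points. Give a special point the index $k=2$ if it is a triple point, and $k=1$ otherwise. Fix a small $\delta$ and a large $M$. Choose a cutoff $\chi$ with $|\nabla\chi|\le C/\mathsf d$ such that:
\begin{itemize}
\item $\chi$ is supported in $\{\im z\le\delta\mathsf d\}$;
\item $\chi=0$ where $\re z$ is within $M\eps^{1/(k+1)}$ of a special point;
\item $\chi=1$ on $\R$ beyond twice that distance.
\end{itemize}
For small $\delta$, the support of $\chi$ avoids $\Gamma$, the segment $[0,i]$, and the Airy discs.

Let $K(z)$ be the factor $K^{\lambda(z)}$ of $(1-\chi)I+\chi V(\re z,\cdot)$, evaluated at $X=e^{4i\nu/\eps}$. It equals $I$ where $\chi=0$, and it jumps across the curves $\lambda=n$.

These curves cross the support of $\chi$ transversally. Indeed, by Proposition \ref{triple}, $\lambda'\ne0$ at each real non-special point where $\lambda$ is an integer. At infinity $\lambda'\asymp1$. If $a_0>0$, then $\lambda\sim-a_0/(2|z|)$ at the origin, and the curves accumulate there. If $a_0=0$, then $\lambda$ stays away from the integers near the origin.

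Near each such curve we multiply $\varrho_n$ in \eqref{Klam} by a cutoff that vanishes for $|\lambda-n|\le M\sqrt\eps$ and equals $1$ for $|\lambda-n|\ge2M\sqrt\eps$. Then $K$ is smooth. We replace $\Psi_0$ by $NKF^{-1}$. On $\R$, wherever all the cutoffs equal $1$, this matrix lies in $SU(2)$, because $K^\dagger N^\dagger NK=F^\dagger F$.

\emph{Near a real triple point.} Continue $N$ across the band, if there is one, so that the formula for $NF^{-1}$ in each of the two charts extends to a half-disc. The two results differ by a left factor $I+e^{-i\zeta^3}\mathsf n(z)$. Here $\mathsf n$ is bounded and analytic with $\mathsf n^2=0$, and $\eps^{1/3}\zeta$ is a conformal coordinate that is real on $\R$. The matrix $\Psi_0$ carries the factor $I+\chi_0e^{-i\zeta^3}\mathsf n$. Suppose that $\chi_0=1$ on the left; the other case is symmetric. Put
\[
\chi_1(\zeta)=\int_{\infty e^{i\pi/6}}^\zeta e^{i\tau^3}d\tau\Big/\int_{\infty e^{i\pi/6}}^{\infty e^{5i\pi/6}}e^{i\tau^3}d\tau .
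\]
Integration by parts gives $(\chi_1-\chi_0)e^{-i\zeta^3}=O((1+|\zeta|)^{-2})$ for $\im\zeta\ge0$. We multiply the parametrix on the left by $I+(\chi_1-\chi_0)e^{-i\zeta^3}\mathsf n$. This replaces $\chi_0$ by the analytic function $\chi_1$. We cut the correction off at a fixed distance, where it is $O(\eps^{2/3})$.

Call the resulting matrix $\Psi$.

\section{The error matrix. Proof of Theorem \ref{main}, part (i)}\label{sec:err}

Let
\[
\omega=\bar\partial\Psi\,\Psi^{-1},\qquad \|\omega\|_*=\sup_z\frac1\pi\iint_{\C^+}\frac{|\omega(z')|}{|z'-z|}\,dA(z').
\]
Put $\gamma=1/3$ if there is a real triple point, and $\gamma=1/2$ otherwise.

\begin{lem}\label{small}
On $\R$, the matrices $\Psi^{\pm1}$ are bounded independently of $M$ and $\eps$. If $M$ is large and $\eps$ is then small, we have $\|\omega\|_*\le1/4$ and
\[
\|\omega\|_{L^1(\C^+)}+\bigl\|\dist(\Psi,SU(2))\bigr\|_{L^1(\R)}=O(\eps^\gamma).
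\]
\end{lem}

\begin{proof}
Boundedness follows from Lemma \ref{WH} and RHP \ref{rhp:N}.

On $\R$, the distance from $\Psi$ to $SU(2)$ has three sources. The cutoff $\chi$ contributes $O(1)$ on intervals of length $O(\eps^{1/(k+1)})$. The cutoff at $\lambda=n$ contributes $O(e^{-\delta|n|})$ on an interval of length $O(\sqrt\eps)$. The correction at a real triple point contributes $O((1+|\zeta|)^{-2})$. The total in $L^1$ is $O(\eps^\gamma)$.

Since $N$ and $X$ are analytic, $\bar\partial$ falls only on the cutoffs and on the dependence of the coefficients of $K$ on $\re z$. After conjugation by $N$, a monomial of order $o$ has size $O(e^{-4oy/\eps})$. Define
\[
g_k(v,v')=|v|^{-1}e^{-c|v|^kv'/\eps}\,\mathbf 1_{\{|v|\ge M\eps^{1/(k+1)}\}},\qquad v'>0 .
\]
Then $|\omega|$ is bounded by a sum of terms of four kinds.
\begin{enumerate}[1.]
\item The outer cutoffs at the triple points give $O(\eps^{2/3})$ on a bounded set.
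\item Away from the special points, the partition of unity and the factors $K_n$ give $O((1+|z|)^{-2}e^{-c\im z/\eps})$. This follows from \eqref{overlap} and Lemma \ref{WH}, taking $n$ to be the integer nearest to $\lambda$.
\item Near a special point $\xi$ we get $O(g_k(\re z-\xi,\im z))$. At the origin this holds because $y\asymp|\re z|\im z$. At the other special points it holds because $|\lambda-n|\asymp|\re z-\xi|^k$ on the support of $\chi$.
\item Near the curve $\lambda=n$, the monomial containing $\varrho_n$ gives $O(e^{-c|n|}g_1(\lambda-n,y))$. The coordinates $(\lambda,y)$ distort lengths by at most a power of $|n|$, so these terms are summable in both norms.
\end{enumerate}
The terms of the first two kinds are $O(\eps^{2/3})$ in $L^1$ and $o(1)$ in $\|\cdot\|_*$.

Direct integration gives $\|g_k\|_{L^1}=O(\eps^{1/(k+1)})$. By scaling, $\|g_k\|_*$ does not depend on $\eps$. For $\eps=1$, the $L^1$ and $L^\infty$ norms of $g_k$ tend to zero as $M\to\infty$. Hence so does $\|g_k\|_*$.
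\end{proof}

Now let $E=\Phi\Psi^{-1}$, so that $\bar\partial E=-E\omega$. By \eqref{Phi}, for large $z$ we have
\begin{equation}\label{Einf}
E=m\,e^{-i(\vartheta-z)\sig/\eps}K^{-1}N^{-1}.
\end{equation}
So $E$ is bounded for each fixed $\eps$, and $E\to I$ as $z\to i\infty$.

Because $\Phi$ is unitary on $\R$, we have $|E|\le C$ there, uniformly in $\eps$. Subtracting from $E$ the solid Cauchy transform of $-E\omega$ leaves a bounded analytic function on $\C^+$. The maximum principle then gives $\|E\|_\infty\le C+2\|\omega\|_*\|E\|_\infty$. Hence $\|E\|_\infty\le2C$.

Extend $E$ to $\C^-$ by $E(z)=\sigma_2\overline{E(\bar z)}\sigma_2$. Its jump on $\R$ is
\[
E_+-E_-=\Phi\,\bigl(\Psi^{-1}-\sigma_2\overline{\Psi^{-1}}\sigma_2\bigr),
\]
which vanishes wherever $\Psi\in SU(2)$. By Lemma \ref{small}, the distribution $\bar\partial E$ on $\C$ is a measure of total mass $O(\eps^\gamma)$. By Liouville's theorem, $E-I$ is its Cauchy transform. Outside a bounded set, this measure is supported in narrow sectors about $\R$. Therefore
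\[
\limsup_{z\to i\infty}|z|\,|E-I|=O(\eps^\gamma).
\]

Far up the imaginary axis $K=I$. There \eqref{Einf} shows that $m$ equals $EY$ times a diagonal matrix tending to $I$. Hence
\[
\psi=2i\lim zm_{12}=2i\lim zY_{12}+O(\eps^\gamma)=\psi_{\rm fg}(\alpha,\eps^{-1}\Omega+\Omega^0)+O(\eps^\gamma).
\]
This proves part (i), with error $O(\eps^{1/2})$ off $\mathcal B$.

\section{Dependence on $(x,t)$. Proof of Theorem \ref{main}, part (iii)}\label{sec:dep}

Fix $(x,t)\notin\mathcal B$. Let $p'$ be the section for a nearby point $(x',t')$, and let $h=|x'-x|+|t'-t|$. By Proposition \ref{exist}(a), $\dist(p,p')\le C(hR^2+1/R)$ on the circle $|\nu|=R$. By Lemma \ref{distlem}, the same bound holds inside. So $p'\to p$ locally uniformly as $h\to0$. Since the distance vanishes on the slits, $\dist(p,p')/\im z\to0$ locally uniformly as well. Uniformly convergent subharmonic functions converge in $H^1_{\rm loc}$, so the Hopf differentials converge too.

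\subsection{Persistence of the charts}
In a chart for $p$, let $f$ be the distance from $p'$ to the geodesic of that chart. It is subharmonic and small. It vanishes near any point where $p$, or $p/y$ on a slit, is not at a vertex.

Near a point of $\HH$ where $p$ is at a vertex and $Q\ne0$, we have $|\nabla f|\ge c$ on $\{f>0\}$. So $\Delta f^2\ge2c^2$ there. If $f$ were positive at the center of a disc of radius $R$, the maximum principle would give $\sup f\ge cR/\sqrt2$ on that disc. So $f$ vanishes near these points also.

The remaining points are isolated, and each is surrounded by a curve on which $f=0$. Hence $f=0$ on compact subsets of the chart. Apply this along a large semicircle, and use that the sets $\Sigma_j^0$ are connected. It follows that they stay in a fixed disc.

So the charts persist. So do the triple points, which are simple zeros of $Q$, the simple real stationary points, and the condition $a_0>0$. Thus $\mathcal S\setminus\mathcal B$ is open and $G$ is locally constant on it. The constructions of Section \ref{sec:par} can be made with the same charts for all nearby $(x',t')$, and all the constants are then locally bounded. This gives the uniform estimate.

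\subsection{The Whitham equations}
In each chart, take the difference of the Busemann functions of $p'$ and $p$ for one end of the geodesic. It is harmonic, it has modulus $\dist(p,p')$, and it changes sign when the other end is used. These differences define an odd harmonic function on the double cover of $\C^+$ branched at the $\alpha_k$, outside shrinking discs about the branch points.

Let $\mathsf m$ be the maximum of $\dist(p,p')$ on a fixed large circle, and divide the differences by $\mathsf m+h$. Every subsequential limit is bounded near the $\alpha_k$, vanishes on $\R$, and equals $\pm\im(az^2+bz)+o(1)$ at infinity. Here $(a,b)$ is the limit of $(t'-t,\,x'-x)/(\mathsf m+h)$. By the maximum principle, the limit is $\pm\im(a\mathsf q+b\mathsf p)$.

If $\mathsf m/h$ were unbounded, some limit would have $a=b=0$ but maximum modulus one on the circle, which is impossible. So $\mathsf m=O(h)$, and $\phi$ is $C^1$ in $(x,t)$, with
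\[
\partial_x\phi=\mathsf p,\qquad\partial_t\phi=\mathsf q .
\]

For $k\ge1$, the point $\alpha_k$ is a simple zero of the analytic function $(\partial_z\phi+(1-j)\partial_z\nu)^2$. So $\alpha_k$ is $C^1$ in $(x,t)$. Implicit differentiation shows that $\partial_x\alpha_k$ and $\partial_t\alpha_k$ are the same multiple of $d\mathsf p(\alpha_k)$ and $d\mathsf q(\alpha_k)$ respectively. These are the Whitham equations, and the constant $\alpha_0$ satisfies them trivially. Differentiating \eqref{phases} gives $\partial_x\Omega_k=2\mathsf p(\alpha_k)$ and $\partial_t\Omega_k=2\mathsf q(\alpha_k)$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
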